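\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\jj}{{j^\ast}}

\title{Products of commutators of real-analytic circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

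\begin{document}
\maketitle

\begin{abstract}
In 1981 Eisenbud, Hirsch and Neumann \cite{EHN} determined which lifts of circle homeomorphisms are products of $g$ commutators. For a smooth or real-analytic lift with translation number $|\tau|<2g-1$, Herman's linearisation theorem gives an expression of the same regularity with $g+1$ commutators. We show that $g$ commutators suffice. In particular, every orientation-preserving real-analytic diffeomorphism of the circle is a single commutator of real-analytic diffeomorphisms. The bound on $\tau$ is sharp, and at $|\tau|=2g-1$ the criterion of Eisenbud, Hirsch and Neumann fails for diffeomorphisms. The analytic case rests on a theorem which approximates smooth solutions of the commutator equation by exact analytic ones.
\end{abstract}

\section{Introduction}

In 1958 Milnor \cite{Milnor} bounded the Euler number of a flat plane bundle over a closed surface, and in 1971 Wood \cite{Wood} did the same for flat circle bundles. For a surface of genus $g$ with one boundary component, the corresponding problem is to decide which holonomies can occur on the boundary. Algebraically, one is given a lift $f$ to $\RR$ of a map of the circle, and asks for lifts $x_1,\ldots,x_{2g}$ such that
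\begin{equation}\label{eq:main}
[x_1,x_2]\cdots[x_{2g-1},x_{2g}]=f .
\end{equation}
Eisenbud, Hirsch and Neumann \cite{EHN} solved this problem for homeomorphisms, in their work on transverse foliations of Seifert bundles. There is a solution if the translation number satisfies $|\tau(f)|<2g-1$, and none if $|\tau(f)|>2g-1$. In the remaining case the answer is read off from the displacement of $f$.

For diffeomorphisms the standard tool is the theorem of Herman \cite{Herman}: for almost every $\alpha$, a smooth or analytic lift with translation number $\alpha$ is conjugate, in its own class of regularity, to the translation $R_\alpha$. Choosing $t$ with $\tau(R_{\alpha-t}f)=\alpha$, one obtains $f=R_t[R_{-\alpha},h]$. If $|\tau(f)|<2g-1$ then $R_t$ is a product of $g$ commutators of lifted M\"obius maps, so $f$ is a product of $g+1$ commutators. To our knowledge this is the best general bound in the literature. It shows that every smooth or analytic circle diffeomorphism which preserves orientation is a product of two commutators. Whether one is enough is asked, for smooth maps, in the problem list \cite{NY}. Linearising one of the unknowns cannot decide this, because if $[a,b]$ has no fixed point on the circle then $a$ and $b$ both have rational rotation numbers.

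In this paper we solve \eqref{eq:main} in the real-analytic category, and also in the smooth one, for every genus and throughout the range $|\tau(f)|<2g-1$. We also show, using the rigidity theorem of Ghys \cite{Ghys}, that the criterion of \cite{EHN} is false for diffeomorphisms when $|\tau(f)|=2g-1$. We do not describe the set of $f$ for which there is a solution at that critical value.

The proof has two parts. First we build a smooth solution by cutting and pasting along orbits. The obstruction to be removed is the conjugacy invariant of Mather (see \cite{Yoccoz}). We confine it to a small interval and cancel it with a Wicks form of genus two. Bump functions are essential to this construction, so the analytic case needs a second argument. The group generated by a solution need not preserve any complex neighbourhood of the circle, and a direct iteration would shrink the domain of holomorphy by a fixed factor at each step. We use expansion to invert the linearised equation on thin strips with no loss of domain, and with bounds independent of the width. The use of rescaling to contract a high derivative goes back to Mather's work on perfectness \cite{Mather}. The iteration which finishes the argument is the usual one of Kolmogorov, Arnold and Moser \cite{Moser}.

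Sections \ref{sec:groups} to \ref{sec:flex} contain definitions and preliminary lemmas, and the main results, Theorems \ref{thm:main} and \ref{thm:approx}, are stated in Section \ref{sec:thms}. Section \ref{sec:app} applies them to commutator length, quadratic equations and actions of surface groups, and treats the critical value. The proofs occupy Section \ref{sec:proof}. Smooth solutions are constructed in Sections \ref{sec:finite} to \ref{sec:isflex} and are made analytic in Sections \ref{sec:linear} and \ref{sec:newton}.

\section{Definitions and main results}

\subsection{Groups of circle maps}\label{sec:groups}

Products of maps are compositions, and $[a,b]=aba^{-1}b^{-1}$. \emph{Periodic} means $1$-periodic. Let $R_t(x)=x+t$ and $T=R_1$. For $r=0,\infty,\omega$, let $G^r$ be the group of increasing homeomorphisms, $C^\infty$ diffeomorphisms or real-analytic diffeomorphisms of $\RR$, respectively, which commute with $T$. Thus $G^r/\langle T\rangle=\Diff^r_+(S^1)$. Each $G^r$ is a convex set of functions, and $G^\omega$ is dense in the topological group $G^0$.

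The \emph{translation number} $\tau(f)=\lim f^n(0)/n$ is continuous on $G^0$ and invariant under conjugation. We have $\tau(f)=l/m$ if and only if $T^{-l}f^m$ has a fixed point. For a positive integer $n$,
\begin{equation}\label{eq:tau}
|\tau(f)|<n \iff |f(x)-x|<n \text{ for all } x\in\RR .
\end{equation}

\begin{theorem}[\cite{EHN}]\label{thm:EHN}
Let $g\ge1$. An element $f\in G^0$ is a product of $g$ commutators in $G^0$ if and only if
\[
\min_x\,(f(x)-x)<2g-1\quad\text{and}\quad \max_x\,(f(x)-x)>1-2g .
\]
In particular, such a product satisfies $|\tau(f)|\le 2g-1$.
\end{theorem}

\begin{lemma}\label{lem:move}
If $n\ge1$ and $|z-y|<2n$, then some product of $n$ commutators in $G^\infty$ sends $y$ to $z$.
\end{lemma}

\begin{proof}
It suffices to treat $n=1$. For $0<\e<1$ there is $h\in G^0$ with $h(y)=y+2-\e$ and $h(y+1-\e/2)<y+2-\e/2$. It is a commutator by Theorem \ref{thm:EHN}. By density, the continuous function $(a,b)\mapsto[a,b](y)-y$ takes values above $2-2\e$ on $(G^\infty)^2$. Reflecting in $y$, it also takes values below $2\e-2$. As its domain is connected, it takes every value in $(-2,2)$.
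\end{proof}

\subsection{Wicks forms and orbits}\label{sec:wicks}

For an open interval $I$ of length less than $1$, let $\cD(I)$ be the group of smooth diffeomorphisms of $I$ with compact support. We regard it as a subgroup of $G^\infty$, extending its elements to commute with $T$ and to be the identity off $I+\ZZ$. The group $\cD(I)$ is perfect \cite{Thurston,Epstein}, and each of its elements is a product of two commutators in $\cD(I)$ \cite{BIP,Tsuboi}. We need this in the shape of the genus two analogue of Wicks' form $ABCA^{-1}B^{-1}C^{-1}$ for a commutator \cite{Wicks}.

\begin{lemma}\label{lem:wicks}
Every element of $\cD(I)$ equals $ABCDA^{-1}B^{-1}C^{-1}D^{-1}$ for some $A,B,C,D\in\cD(I)$.
\end{lemma}

\begin{proof}
This word equals $[A,B][BAC,DA^{-1}B^{-1}]$. To obtain $[A,B][Y,Z]$, take $C=(BA)^{-1}Y$ and $D=ZBA$.
\end{proof}

The next lemma is the familiar device of sliding a perturbation along an orbit.

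\begin{lemma}\label{lem:slide}
Let $h\in G^\infty$ and suppose that $I,h(I),\ldots,h^m(I)$ are pairwise disjoint modulo $1$. Let $\phi_0,\ldots,\phi_m\in\cD(I)$ be supported in $E\subset I$, and suppose that $\phi_m\cdots\phi_1\phi_0=\id$. Then
\[
\Big(\prod_{j=0}^m h^j\phi_jh^{-j}\Big)h=khk^{-1}
\]
for some $k\in G^\infty$ supported, modulo $1$, in $\bigcup_{j=0}^{m}h^j(E)$.
\end{lemma}

\begin{proof}
Put $\psi_j=\phi_j\cdots\phi_0$, so that $\psi_{-1}=\psi_m=\id$, and let $k=\prod_{j=0}^{m-1}h^j\psi_jh^{-j}$. The groups $h^j\cD(I)h^{-j}$, $0\le j\le m$, commute with each other. Hence $khk^{-1}h^{-1}=\prod_{j=0}^m h^j\psi_j\psi_{j-1}^{-1}h^{-j}$, and $\psi_j\psi_{j-1}^{-1}=\phi_j$.
\end{proof}

\subsection{The surface word}\label{sec:word}

Write the left side of \eqref{eq:main} as
\[
w=y_{4g}\cdots y_2y_1,\qquad y_j=x_{i(j)}^{\sigma_j},\quad \sigma_j=\pm1 .
\]
Let $p_j=y_j\cdots y_1$, so that $p_0=1$ and $p_{4g}=w$. Put
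\[
(u_j,v_j)=\begin{cases}(p_{j-1},p_j)&\text{if }\sigma_j=1,\\ (p_j,p_{j-1})&\text{if }\sigma_j=-1.\end{cases}
\]
In both cases $v_j=x_{i(j)}u_j$. Let $\jj$ be the other index with $i(\jj)=i(j)$. The \emph{side pairings} of $w$ are the words
\[
s_j=u_{\jj}^{-1}u_j=v_{\jj}^{-1}v_j .
\]
Note that $s_{\jj}=s_j^{-1}$.

\begin{lemma}\label{lem:gen}
The side pairings generate the free group on $x_1,\ldots,x_{2g}$.
\end{lemma}

\begin{proof}
For $w=[a,b]$ they are, up to inversion, $A=bab^{-1}$ and $AbA^{-1}$, which generate $\langle a,b\rangle$. In general each commutator of $w$ contributes such a pair, conjugated by the product of the commutators to its right. The lemma follows by induction from the right.
\end{proof}

Given a tuple $\bx\in(G^\infty)^{2g}$, we use the same letters for the values of these words at $\bx$. Let $\cV$ be the space of smooth real periodic functions. Define $L_\bx:\cV^{2g}\to\cV$ by
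\begin{equation}\label{eq:L}
L_\bx\xi=\sum_{j=1}^{4g}\sigma_j\,\frac{\xi_{i(j)}\circ u_j}{v_j'} .
\end{equation}
As we shall see in Section \ref{sec:newton}, the derivative of $w$ at $\bx$ in the direction $\xi$ is $w(\bx)'\,L_\bx\xi$.

\subsection{Flexible groups}\label{sec:flex}

We regard elements of $\cV$ as vector fields on the circle, with pull-back $\gamma^*X=(X\circ\gamma)/\gamma'$.

\begin{definition}\label{def:flex}
A subgroup $\Gamma$ of $G^\infty$ is \emph{flexible} if
\begin{enumerate}[(i)]
\item\label{it:F1} $\sup_{\gamma\in\Gamma}\gamma'(x)=\infty$ for every $x\in\RR$, and
\item\label{it:F2} the only distribution $\mu:\cV\to\RR$ with $\mu(\gamma^*X)=\mu(X)$ for all $\gamma\in\Gamma$ and $X\in\cV$ is $\mu=0$.
\end{enumerate}
\end{definition}

Flexibility passes to conjugates and to larger subgroups of $G^\infty$. Moreover $\Gamma$ is flexible if and only if $\langle\Gamma,T\rangle$ is.

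\begin{lemma}\label{lem:flex}
Suppose that $\bx\in(G^\infty)^{2g}$ generates a flexible group $\Gamma$.
\begin{enumerate}[(a)]
\item\label{it:dense} The image of $L_\bx$ is dense in $\cV$.
\item\label{it:expand} After conjugating $\bx$ by a suitable element of $G^\omega$, we have $\max_j s_j'(x)>1$ for all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{it:dense} Given $j$ and $X\in\cV$, let $\xi_{i(j)}=x_{i(j)}'\cdot(u_{\jj}^{-1})^*X$, and let the other components of $\xi$ be zero. Then $L_\bx\xi=\sigma_j(s_j^*X-X)$. A distribution which vanishes on the image of $L_\bx$ is therefore $\Gamma$-invariant, by Lemma \ref{lem:gen}, and so is zero. Now apply the Hahn--Banach theorem.

\ref{it:expand} Let $M_k(x)$ be the maximum of $\gamma'(x)$ over all products $\gamma$ of at most $k$ side pairings. By compactness there are $n\ge1$ and $0<\theta<1$ with $\theta^nM_n>1=M_0$ everywhere. Put $M=\max_{0\le k<n}\theta^kM_k$. If $s$ ranges over the side pairings and the identity, then
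\[
\max_s M(s(x))s'(x)=\max_{0\le k<n}\theta^kM_{k+1}(x)\ge\theta^{-1}M(x)>M(x).
\]
So $\max_jM(s_j(x))s_j'(x)>M(x)$ for all $x$. This persists when $M$ is replaced by a nearby positive trigonometric polynomial, which we scale to have mean $1$. A primitive $h$ of that polynomial lies in $G^\omega$, and $h\bx h^{-1}$ has the required property.
\end{proof}

\subsection{The main theorems}\label{sec:thms}

\begin{theorem}\label{thm:main}
Let $r=\omega$ or $r=\infty$, and let $g\ge1$. Every $f\in G^r$ with $|\tau(f)|<2g-1$ is a product of $g$ commutators of elements of $G^r$.
\end{theorem}

\begin{theorem}\label{thm:approx}
Suppose that $\bar\bx\in(G^\infty)^{2g}$ generates a flexible group and that $f=w(\bar\bx)$ is real-analytic. Then $\bar\bx$ is a $C^\infty$ limit of tuples $\bx\in(G^\omega)^{2g}$ with $w(\bx)=f$.
\end{theorem}

Both theorems are proved in Section \ref{sec:proof}.

\section{Applications}\label{sec:app}

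Throughout this section $r$ is $\omega$ or $\infty$.

\subsection{Commutator length}

Every circle diffeomorphism which preserves orientation has a lift with $0\le\tau<1$. So the case $g=1$ of Theorem \ref{thm:main} gives the following.

\begin{corollary}
Every element of $\Diff^\omega_+(S^1)$ is a commutator of two elements of $\Diff^\omega_+(S^1)$. The same holds in $\Diff^\infty_+(S^1)$.
\end{corollary}

Theorems \ref{thm:EHN} and \ref{thm:main} together give the commutator length $\cl$ in the universal cover.

\begin{corollary}\label{cor:cl}
Let $f\in G^r$, $f\ne\id$. If $\tau(f)$ is not an odd integer then
\[
\cl_{G^r}(f)=\cl_{G^0}(f)=\left\lfloor\frac{|\tau(f)|+3}{2}\right\rfloor .
\]
If $|\tau(f)|=2g-1$ then $\cl_{G^r}(f)$ is $g$ or $g+1$.
\end{corollary}

\subsection{The critical value}

Both values in the last statement occur. The value $g$ is attained by the boundary holonomy of a hyperbolic surface of genus $g$ with one geodesic boundary component. For the other we use the theorem of Ghys \cite{Ghys}: a smooth orientation-preserving action on the circle of the fundamental group of a closed orientable surface of genus $n\ge2$, with Euler number $\pm(2n-2)$, is smoothly conjugate to an action by M\"obius maps.

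\begin{proposition}
For each $g\ge1$ there is $f\in G^\omega$ with $\tau(f)=2g-1$ which is a product of $g$ commutators in $G^0$, but not in $G^\infty$.
\end{proposition}

\begin{proof}
Let $h$ be the time-one map of the vector field $\sin(4\pi x)$, and let $f=T^{2g-1}h$. Since $h(x)<x$ for some $x$, Theorem \ref{thm:EHN} shows that $f$ is a product of $g$ commutators in $G^0$. Suppose that it is such a product in $G^\infty$. As $R_{1/4}hR_{-1/4}=h^{-1}$, the element
\[
T^{4g-2}=f\cdot R_{1/4}fR_{-1/4}
\]
is then a product of $2g$ smooth commutators. This defines a smooth action of the surface group of genus $2g$, with Euler number $\pm(4g-2)$, in which some element acts as $h$. But $h$ has exactly four fixed points on the circle, so is not conjugate to a M\"obius map.
\end{proof}

\subsection{Quadratic equations and surface groups}

Since $G^r$ is dense in $G^0$ and $\tau$ is continuous, Theorem \ref{thm:main} extends at once to surfaces with several boundary components.

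\begin{corollary}
Let $g\ge1$ and $c_1,\ldots,c_t\in G^r$. If $|\tau(\prod_i h_ic_ih_i^{-1})|<2g-1$ for some $h_1,\ldots,h_t\in G^0$, then the equation
\[
[x_1,x_2]\cdots[x_{2g-1},x_{2g}]=\prod_{i=1}^t z_ic_iz_i^{-1}
\]
in the variables $x_i,z_i$ has a solution in $G^r$.
\end{corollary}

The same condition with a weak inequality is necessary, even for a solution in $G^0$. For closed surfaces we have the following consequence of Theorem \ref{thm:approx}.

\begin{corollary}
Let a closed orientable surface group act on the circle by orientation-preserving smooth diffeomorphisms. If the $C^\infty$ closure of its image contains $\mathrm{PSL}(2,\RR)$, then the action is a $C^\infty$ limit of real-analytic actions.
\end{corollary}

\begin{proof}
Lifts of the standard generators satisfy $w(\bar\bx)=T^n$ for some $n$, so it suffices to check flexibility. Condition \ref{it:F1} of Definition \ref{def:flex} is inherited from the M\"obius group. An invariant distribution is invariant under the closure, hence under rotations, so is a multiple of $X\mapsto\int_0^1X$. The multiple is zero, since $\int_0^1\gamma^*1=\int_0^1 1/\gamma'>1$ for a M\"obius map $\gamma$ which is not a rotation.
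\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:approx}}\label{sec:proof}

Theorem \ref{thm:main} is proved in Section \ref{sec:finite} when $f$ has finite order modulo $\langle T\rangle$. For all other $f$ it follows from Theorem \ref{thm:approx} and the next proposition, which is proved in Sections \ref{sec:two} to \ref{sec:isflex}.

\begin{proposition}\label{prop:smooth}
Let $f\in G^\infty$ have infinite order modulo $\langle T\rangle$, and let $|\tau(f)|<2g-1$. Then $f=w(\bx)$ for some $\bx\in(G^\infty)^{2g}$ which generates a flexible group.
\end{proposition}

\subsection{Elements of finite order}\label{sec:finite}

Suppose that $f\in G^r$ and $f^m=T^l$, with $m\ge1$. The map $h=\frac1m\sum_{j=0}^{m-1}f^j$ lies in $G^r$ and satisfies $hf=R_{l/m}h$. It is therefore enough to write $R_t$, for $0<|t|<2g-1$, as a product of $g$ commutators of lifted M\"obius maps. This is classical, and we recall the argument.

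Take a regular hyperbolic $4g$-gon with centre $o$ and angle sum $\theta\in(0,(4g-2)\pi)$, and pair its sides in the standard way for a surface of genus $g$. The transformation associated to the single cycle of vertices is a product of $g$ commutators of the pairing isometries, and is a rotation through $\pm\theta$ about a vertex. The corresponding product of commutators of lifts is thus conjugate, by a lifted M\"obius map, to $R_{t(\theta)}$, where $t(\theta)$ is continuous and congruent to $\pm\theta/2\pi$ modulo $1$. As $\theta\to(4g-2)\pi$ the polygon shrinks to $o$ and the pairing isometries tend to rotations about $o$, so $t(\theta)\to0$. Hence $|t(\theta)|=2g-1-\theta/2\pi$, which takes every value in $(0,2g-1)$. Taking inverses gives the other sign.

\subsection{Construction of two north--south maps}\label{sec:two}

Let $f$ be as in Proposition \ref{prop:smooth}.

\begin{lemma}\label{lem:choice}
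There are a product $w_0$ of $g-1$ commutators in $G^\infty$, a point $p$ which is not $f$-periodic modulo $1$, and an element $F=T^{-l}f^m$ with $m\ne0$, such that $d=w_0f^{-1}$ satisfies
\begin{equation}\label{eq:d}
d(x)\ne x\quad\text{and}\quad |d(x)-y|<1
\end{equation}
for all $x,y$ in the closed interval $H$ with end points $p$ and $F(p)$.
\end{lemma}

\begin{proof}
There is a point $q$ such that $p$ and $F$ can be chosen with $p$ non-periodic and $H$ in any given neighbourhood of $q$. Indeed, if $\tau(f)$ is irrational, take $p=q$ to be recurrent modulo $1$. If $\tau(f)=l/m$ in lowest terms, then $F=T^{-l}f^m$ has fixed points and is not the identity. In this case let $q$ be a boundary point of its fixed set, and let $p$ be a nearby point which $F$ moves.

By \eqref{eq:tau}, $|f^{-1}(q)-q|<2g-1$. If $g\ge2$, Lemma \ref{lem:move} gives $w_0$ with $0<|d(q)-q|<1$. If $g=1$ and $f(q)\ne q$, the same holds with $w_0=\id$. In both cases \eqref{eq:d} holds when $H$ is close to $q$. Finally, suppose that $g=1$ and $f(q)=q$. Then $F=f$ and $d=f^{-1}$ has no fixed point between $p$ and $f(p)$. The second condition in \eqref{eq:d} again holds when $H$ is close to $q$.
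\end{proof}

Conjugation by $x\mapsto-x$ is an automorphism of $G^\infty$ which preserves flexibility, so we may assume that $d(x)>x$ on $H$. Replacing $(p,F)$ by $(F(p),F^{-1})$ if necessary, we may also assume that $F(p)>p$. Choose an open interval $P\ni p$ so small that
\begin{itemize}
\item the intervals $f^j(P)$, for $j$ between $0$ and $m$ inclusive, are pairwise disjoint modulo $1$;
\item $x<d(x)<y+1$ for all $x,y$ in the convex hull of $P\cup F(P)$.
\end{itemize}
Pick $z_-<z_0$ in $P$, and put $z_+=F(z_0)$. Then
\[
z_-<z_0<F(z_-)<z_+<d(z_+)<z_-+1 .
\]

Call an element of $G^\infty$ a \emph{north--south map} if it has exactly two fixed points modulo $1$: a \emph{source}, with derivative greater than $1$, and a \emph{sink}, with derivative less than $1$. We construct a north--south map $a$, with source $z_-$ and sink $z_+$, such that $c=da$ is also a north--south map.

\medskip
\noindent\textbf{Step 1. The interval $[z_-,z_+]$.}
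Let $\lambda:[0,20]\to[30,70]$ be an increasing diffeomorphism with
\[
\lambda(t)=t+30\ \text{ on }[0,12],\qquad \lambda(t)=2t+30\ \text{ on }[14,20].
\]
Choose an increasing smooth embedding $\chi:[0,20]\to(z_-,z_0)$, and define $\chi$ on $[30,70]$ by
\begin{equation}\label{eq:chi}
\chi(\lambda(t))=F(\chi(t)),\qquad 0\le t\le20 .
\end{equation}
Then $\chi([30,70])\subset(F(z_-),z_+)$. Extend $\chi$ to a diffeomorphism $\RR\to(z_-,z_+)$ which equals $z_-+2^t$ near $-\infty$ and $z_+-2^{-t}$ near $+\infty$. Define $a(\chi(t))=\chi(t+1)$. This map is affine near $z_-$ and $z_+$, with slopes $2$ and $1/2$, and we continue it by the same affine formulae slightly beyond these points. On $[z_-,z_+]$ we have $c(x)\ge d(x)>x$.

\medskip
\noindent\textbf{Step 2. The interval $[z_+,z_-+1]$.}
Here we define $c$, and put $a=d^{-1}c$. Near the end points $c$ is already determined. We have $d>\id$ on $[z_+,d^2(z_+)]$ and near $z_-+1$. So we may choose
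\[
d(z_+)<y_+<y_-<z_-+1
\]
with $d>\id$ on $[z_+,y_+]$ and on $[y_-,z_-+1]$. Let $c$ fix $y_+$ and $y_-$, and be affine near them with slopes $1/2$ and $2$ respectively. Complete $c$ to a diffeomorphism such that
\begin{align*}
x<c(x)<d(x)&\quad\text{on }(z_+,y_+)\text{ and on }(y_-,z_-+1),\\
c(x)<\min\{x,d(x)\}&\quad\text{on }(y_+,y_-).
\end{align*}
This is possible because the four prescribed germs satisfy these inequalities, their values are in increasing order, and the bounds are strictly increasing functions. Explicitly, on each of the three remaining gaps interpolate linearly, and then take the maximum with the lower bound plus a small constant and the minimum with the upper bound minus a small constant. The result is strictly increasing and may be smoothed.

\medskip
Extend $a$ and $c$ to commute with $T$. Both are north--south maps, both are affine of slope $2$ near their sources, and
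\begin{equation}\label{eq:ac}
f=ac^{-1}w_0 .
\end{equation}

\subsection{Making the two maps conjugate}\label{sec:conj}

We shall find $\theta\in G^\infty$ such that $\theta f$ is conjugate to $f$ and $\theta a$ is conjugate to $c$.

Note that $20<\chi^{-1}(z_0)<30$. Choose an open interval $K\ni z_+$, to the right of $\chi(71)$ and with closure in $F(P)$, so small that $J=F^{-1}(K)$ is the image under $\chi$ of a subinterval of $(20,30)$ of length less than $1$. Then $J=a^n(I)$ for some open interval $I\subset\chi((0,2))$ and some integer $n$ with $20\le n\le29$. The intervals $a^j(I)$ are pairwise disjoint modulo $1$.

\begin{lemma}
There is $\phi\in\cD(K)$ such that $a_1=\phi a$ is conjugate to $c$ in $G^\infty$.
\end{lemma}

\begin{proof}
A translation conjugates $a$ near its source $z_-+1$ to $c$ near its source $y_-$. By iteration it extends to a diffeomorphism $h:(z_+,z_++1)\to(y_+,y_++1)$ with $ha=ch$. Let $B=[z_++\e,z_++1-\e]$, where $\e$ is so small that $z_-+1\in B$ and $[z_+-\e,z_++\e]\subset K$. Choose $b\in G^\infty$ equal to $h$ on $B$. Since $a^{-1}(B)\subset B$, the map $\phi=b^{-1}cba^{-1}$ is the identity on $B$, so lies in $\cD(K)$.
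\end{proof}

The element $F^{-1}\phi^{-1}F$ lies in $\cD(J)$, so equals $a^n\beta a^{-n}$ for some $\beta\in\cD(I)$. By Lemma \ref{lem:wicks} we can write
\[
\beta=\alpha_0\alpha_1\alpha_2\alpha_3\,\alpha_0^{-1}\alpha_1^{-1}\alpha_2^{-1}\alpha_3^{-1},\qquad \alpha_j\in\cD(I).
\]
Define
\[
\kappa=(a^n\beta a^{-n})\prod_{j=0}^3a^j\alpha_ja^{-j}\in\cD(P),\qquad \theta=\kappa\cdot F\kappa^{-1}F^{-1}.
\]

First, $F\kappa^{-1}F^{-1}=f^m\kappa^{-1}f^{-m}$. Apply Lemma \ref{lem:slide} to $f$, starting from $P$ if $m>0$ and from $f^m(P)$ if $m<0$. It gives
\begin{equation}\label{eq:k}
\theta f=kfk^{-1},
\end{equation}
where $k$ is supported, modulo $1$, in the sets $f^j(\supp\kappa)$ with $j$ between $0$ and $m$.

Second, $F=a^{30}$ on $\chi([0,12])$, by \eqref{eq:chi}. Therefore
\[
\theta a=\Big(\prod_{j=0}^3a^j\alpha_ja^{-j}\Big)\,(a^n\beta a^{-n})\,\Big(\prod_{j=0}^3a^{30+j}\alpha_j^{-1}a^{-30-j}\Big)\,a_1 .
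\]
In the brackets we may replace $a$ by $a_1$, since $a^j=a_1^j$ on $I$ for $0\le j\le33$. The product of the perturbations, in the order required by Lemma \ref{lem:slide}, is
\[
\alpha_3^{-1}\alpha_2^{-1}\alpha_1^{-1}\alpha_0^{-1}\cdot\beta\cdot\alpha_3\alpha_2\alpha_1\alpha_0=\id .
\]
So $\hat a=\theta a$ is conjugate to $a_1$, and hence $c=\hat b\hat a\hat b^{-1}$ for some $\hat b\in G^\infty$. By \eqref{eq:ac} and \eqref{eq:k},
\begin{equation}\label{eq:sol}
kfk^{-1}=[\hat a,\hat b]\,w_0 .
\end{equation}
Thus $f$ is a product of $g$ commutators in $G^\infty$.

\subsection{Flexibility of the solution}\label{sec:isflex}

The group generated by $T$ and the entries of the commutators in \eqref{eq:sol} contains $\hat F=kFk^{-1}$. To finish the proof of Proposition \ref{prop:smooth} it suffices to show that $\Gamma=\langle\hat a,\hat F,T\rangle$ is flexible.

The support of $\kappa$ lies in $\chi((0,5))\cup J$, and $\theta$ is the identity on the images under $\chi$ of $U_1=(5,20)$ and $U_2=(35,71)$. By the choice of $P$, the map $k$ fixes $P\setminus\supp\kappa$ and its image under $F$ pointwise. So $\hat F=F$ on $P\setminus\supp\kappa$. In the coordinate $t$ given by $\chi$ we therefore have
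\begin{equation}\label{eq:local}
\begin{aligned}
\hat a(t)&=t+1&&\text{if } t+1\in U_1\cup U_2,\\
\hat F(t)&=t+30&&\text{if } 5\le t\le12,\\
\hat F(t)&=2t+30&&\text{if } 14\le t\le20.
\end{aligned}
\end{equation}

Every $\Gamma$-orbit meets $Q=\chi([14,15])$. Indeed, $\hat a$ is a north--south map with source $z_-$. Its sink lies in $K$, because it maps the closure of $K$ into $K$. So every point of $(z_-,z_-+1)$ can be moved into $K$, and so can $z_-$, since $\hat F(z_-)=F(z_-)$ lies in that interval. Next, $\hat F^{-1}(K)=J$. Finally, $J$ lies between the source and the sink of $\hat a$, and $Q$ is a fundamental interval for $\hat a$ there.

Let $t\in[14,15]$. Apply $\hat F$ to reach $[58,60]$, then a negative power of $\hat a$ to reach $[37,38]$, then $\hat F^{-1}$ and then $\hat a^7$. By \eqref{eq:local} we return to $[14,15]$, with derivative $2$ in the coordinate $t$. Repeating this, we see that condition \ref{it:F1} of Definition \ref{def:flex} holds on $Q$, and hence everywhere.

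Now let $\mu$ be a $\Gamma$-invariant distribution, written in the coordinate $t$. By the first line of \eqref{eq:local}, on each of $U_1$ and $U_2$ it agrees with a periodic distribution on $\RR$. By the second line these two periodic distributions are the same, say $\mu_0$. Since $\mu$ is paired with vector fields, the third line gives $\mu_0(t)=4\mu_0(2t)$ on $(14,20)$, and so on $\RR$ by periodicity. The Fourier coefficients of $\mu_0$ thus satisfy $c_j=0$ for odd $j$, and $c_{2j}=4c_j$ for all $j$. So $\mu_0=0$. The support of $\mu$ is then a $\Gamma$-invariant set which misses $Q$, and so is empty. This proves condition \ref{it:F2}, and Proposition \ref{prop:smooth}.

\subsection{The linearised equation on a thin strip}\label{sec:linear}

We turn to Theorem \ref{thm:approx}, and return to the notation of Section \ref{sec:word}. Values of words at $\bar\bx$ carry a bar. The statement is unchanged by conjugation in $G^\omega$. So by Lemma \ref{lem:flex}\ref{it:expand} we may choose $\Lambda>1$ and a smooth periodic partition of unity $\psi_1,\ldots,\psi_{4g}$ such that
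\[
\bar s_j'\ge\Lambda\quad\text{on }\supp\psi_j .
\]
Fix any integer $\nu\ge2$ with
\begin{equation}\label{eq:nu}
8g\Lambda^{1-\nu}\le1/8 .
\end{equation}

Let $S_\delta=\{z\in\CC:|\im z|<\delta\}$. All holomorphic functions below are real on $\RR$. For a periodic holomorphic function $h$ on $S_\delta$, put
\[
\|h\|_{k,\delta}=\max_{0\le l\le k}\ \sup_{S_\delta}|h^{(l)}| .
\]

\begin{definition}
Let $0<\delta\le\eta$. A tuple $\bx\in(G^\omega)^{2g}$ is \emph{$(\delta,\eta)$-close} if every $p_j$ extends holomorphically to $S_\delta$, and
\[
|p_j^{(l)}(z)-\bar p_j^{(l)}(\re z)|\le\eta\qquad\text{for } z\in S_\delta,\ 0\le l\le\nu+1 .
\]
A \emph{correction} for $\bx$ is a $2g$-tuple $\xi$ of real-analytic periodic functions such that every $\xi_{i(j)}\circ u_j$ extends holomorphically to $S_\delta$. Its norm is $|\xi|=\max_j\|\xi_{i(j)}\circ u_j\|_{\nu,\delta}$.
\end{definition}

The point of the next proposition is that the strip is the same on both sides, and that the constants do not depend on its width.

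\begin{proposition}\label{prop:linear}
There are $\eta_0>0$ and $C_0$ with the following property. Let $\bx$ be $(\delta,\eta)$-close, with $\eta\le\eta_0$, and let $e$ be periodic and holomorphic on $S_\delta$ with $\|e\|_{\nu,\delta}<\infty$. Then there is a correction $\xi$ with $L_\bx\xi=e$ and $|\xi|\le C_0\|e\|_{\nu,\delta}$.
\end{proposition}

We need the standard fact that a cut-off on a thin set can be made holomorphic at small cost.

\begin{lemma}\label{lem:dbar}
Let $\Omega\subset S_\e$, with $\e\le1$, be open and invariant under $T$ and complex conjugation. Let $\phi$ be a smooth periodic function on $\Omega$ with $\phi(\bar z)=\overline{\phi(z)}$ and $|\bar\partial\phi|\le M$. Then there is a holomorphic function $Y$ on $\Omega$, with the same two symmetries, such that $|Y-\phi|\le CM\sqrt\e$. Here $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The function $\cot\pi z$ is a fundamental solution for $\bar\partial$ on $\CC/\ZZ$. So
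\[
Y(z)=\phi(z)-\iint_{\Omega/\ZZ}\bar\partial\phi(\zeta)\cot\pi(z-\zeta)\,dA(\zeta)
\]
is holomorphic on $\Omega$, and it has both symmetries. For $|s|\le1/2$ and $|t|\le2$, we have $|\cot\pi(s+it)|\le C'|st|^{-1/2}$ with $C'$ absolute. Integrating over $|s|\le1/2$, $|t|\le2\e$ gives the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
It is enough to find, when $\|e\|_{\nu,\delta}\le1$, a correction of uniformly bounded norm with $\|L_\bx\xi-e\|_{\nu,\delta}\le1/2$. One then repeats with the remainder and sums a geometric series. We take $\eta$ small throughout. Constants implied by $O(\cdot)$ depend only on $\bar\bx$, the $\psi_j$ and $\nu$.

Write $e=e_1+e_2$, where $e_1$ is the convolution of $e$, along horizontal lines, with the Fej\'er kernel of degree $N$. Then $e_1$ is a real trigonometric polynomial of degree at most $N$, and
\[
\|e_2\|_{\nu,\delta}\le2,\qquad\|e_2\|_{\nu-1,\delta}\le\e_N,
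\]
where $\e_N$ depends only on $N$ and tends to $0$. Put $E=e_2^{(\nu)}$ and $\e=\e_N+\sqrt\eta$. We treat $e_2$ in Steps 1 to 3, and $e_1$ in Step 4.

\medskip
\noindent\textbf{Step 1. Comparing the two occurrences of a letter.}
Each $u_j$ has derivative with positive real part on the convex set $S_\delta$, so is injective there. Moreover
\[
\re u_j(z)=\bar u_j(\re z)+O(\eta),\qquad \im u_j(z)=(\bar u_j'(\re z)+O(\eta))\im z .
\]
Suppose that $z,\zeta\in S_\delta$ and $u_j(z)=u_{\jj}(\zeta)$. Then $\re\zeta=\bar s_j(\re z)+O(\eta)$. Since $\bar u_j=\bar u_{\jj}\bar s_j$ and $\bar v_j=\bar v_{\jj}\bar s_j$, it follows, on writing $m=\bar s_j'(\re z)$, that
\begin{equation}\label{eq:compare}
\im\zeta=(m+O(\eta))\im z,\qquad
\frac{u_j'(z)}{u_{\jj}'(\zeta)}=m+O(\eta),\qquad
\frac{v_j'(z)}{v_{\jj}'(\zeta)}=m+O(\eta).
\end{equation}

For $i=i(j)$ let $\Omega_i=u_j(S_\delta)\cup u_{\jj}(S_\delta)$. Define $\phi_j$ on $\Omega_i$ by
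\[
\phi_j(u_j(z))=\sigma_j\,\psi_j(\re z)\,E(z)\,\frac{v_j'(z)}{u_j'(z)^{\nu}},\qquad z\in S_\delta,
\]
and by $\phi_j=0$ off $u_j(S_\delta)$.

This function is smooth on $\Omega_i$. To see this, suppose that $u_j(z_n)$ converges to a point of $u_{\jj}(S_\delta)$, where $\re z_n\in\supp\psi_j$. By \eqref{eq:compare}, eventually $|\im z_n|\le\delta/\sqrt\Lambda$. So the $z_n$ accumulate inside $S_\delta$, and the limit point lies in $u_j(S_\delta)$. Thus the support of $\phi_j$ in $\Omega_i$ is contained in the open set $u_j(S_\delta)$, as required. Both $\phi_j$ and $\bar\partial\phi_j$ are $O(1)$.

\medskip
\noindent\textbf{Step 2. The correction for $e_2$.}
The set $\Omega_i$ lies in a strip of width $O(\eta)$. By Lemma \ref{lem:dbar} there is a periodic holomorphic function on $\Omega_i$ of the form
\[
Y_i=\phi_j+\phi_{\jj}+O(\sqrt\eta).
\]
On $\RR$ we compare it with the periodic function
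\[
X_i=\sum_{j:\,i(j)=i}\sigma_j\,(\psi_je_2v_j')\circ u_j^{-1}.
\]
The derivatives of $X_i$ of orders $0,\ldots,\nu-1$ are $O(\e_N)$, and $X_i^{(\nu)}=\phi_j+\phi_{\jj}+O(\e_N)$. So $Y_i=X_i^{(\nu)}+O(\e)$ on $\RR$, and in particular the mean of $Y_i$ over $[0,1]$ is $O(\e)$.

Let $\xi_i$ be the periodic function of mean zero whose $\nu$-th derivative is $Y_i$ minus its mean. The mean and the $\nu$-th derivative of $\xi_i-X_i$ are $O(\e)$. Hence $\xi_i^{(l)}=O(\e)$ on $\RR$ for $l<\nu$. Now $\xi_i^{(\nu)}\circ u_j$ extends holomorphically to $S_\delta$, and $(\xi_i^{(l)}\circ u_j)'=(\xi_i^{(l+1)}\circ u_j)\,u_j'$. Integrating along vertical segments, by descending induction on $l$, we find that all these functions extend holomorphically, and that on $S_\delta$
\begin{equation}\label{eq:xi}
\xi_i^{(\nu)}\circ u_j=(\phi_j+\phi_{\jj})\circ u_j+O(\e),\qquad \xi_i^{(l)}\circ u_j=O(\e)\quad(l<\nu).
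\end{equation}
So $\xi$ is a correction, with $|\xi|=O(1)$.

\medskip
\noindent\textbf{Step 3. The error for $e_2$.}
By \eqref{eq:L} and \eqref{eq:xi}, we have $\|L_\bx\xi-e_2\|_{\nu-1,\delta}=O(\e)$ and
\[
(L_\bx\xi)^{(\nu)}=\sum_j\sigma_j\,(\phi_j\circ u_j)\frac{(u_j')^\nu}{v_j'}
+\sum_j\sigma_{\jj}\,(\phi_j\circ u_{\jj})\frac{(u_{\jj}')^\nu}{v_{\jj}'}+O(\e).
\]
The first sum is exactly $E$. The $j$-th term of the second vanishes at $\zeta$ unless $u_{\jj}(\zeta)=u_j(z)$ for some $z\in S_\delta$ with $\re z\in\supp\psi_j$. In that case, by \eqref{eq:compare}, its modulus is at most
\[
|E(z)|\,\left|\frac{v_j'(z)}{v_{\jj}'(\zeta)}\right|\,\left|\frac{u_{\jj}'(\zeta)}{u_j'(z)}\right|^{\nu}\le2\Lambda^{1-\nu}+O(\eta).
\]
So \eqref{eq:nu} gives $\|L_\bx\xi-e_2\|_{\nu,\delta}\le1/8+O(\e)$. Fix $N$ so large that this is at most $1/4$ for all sufficiently small $\eta$.

\medskip
\noindent\textbf{Step 4. The correction for $e_1$.}
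The function $e_1$ is a linear combination of the $2N+1$ functions $1$, $\cos2\pi nz$ and $\sin2\pi nz$, $1\le n\le N$, with coefficients of modulus at most $2$. By Lemma \ref{lem:flex}\ref{it:dense}, for each of these functions $\beta$ we may fix a tuple $\xi^\beta$ of trigonometric polynomials with
\[
\|L_{\bar\bx}\xi^\beta-\beta\|_{C^\nu(\RR)}\le\frac1{16(2N+1)} .
\]
The derivatives of $L_\bx\xi^\beta$ up to order $\nu$ involve only those of the $p_j$ up to order $\nu+1$. So if $\eta$ is small enough then
\[
\|L_\bx\xi^\beta-\beta\|_{\nu,\delta}\le\frac1{8(2N+1)},
\]
and $|\xi^\beta|$ is bounded independently of $\bx$ and $\delta$. The corresponding linear combination of the $\xi^\beta$ solves the equation for $e_1$ with error at most $1/4$. Adding it to the correction of Step 2 completes the proof.
\end{proof}

\subsection{The iteration}\label{sec:newton}

Fix $0<\eta\le\eta_0$. We consider only $\delta\le\eta$ so small that $f$ is holomorphic on $S_{2\delta}$. Recall that $w(\bx)=p_{4g}$.

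\begin{lemma}\label{lem:start}
For all sufficiently small $\delta$ there is a $(\delta,\eta/2)$-close tuple $\bx$ with $\|f-w(\bx)\|_{\nu,\delta}\le(\delta/4)^{\nu+3}$.
\end{lemma}

\begin{proof}
Say that a family $h_\delta\in G^\omega$ \emph{tracks} $\bar h\in G^\infty$ if, for all fixed $A$ and $k$, the following hold as $\delta\to0$:
\begin{itemize}
\item $h_\delta$ extends holomorphically to $S_{A\delta}$, with $\|h_\delta-\id\|_{k,A\delta}$ bounded;
\item $\delta^{-k}\|h_\delta-\bar h\|_{C^k(\RR)}\to0$.
\end{itemize}
Truncating the Fourier series of $\bar h-\id$ at frequency $1/\delta$ gives such a family, because the coefficients decay faster than any power and $|e^{2\pi inz}|\le e^{2\pi A}$ on $S_{A\delta}$ for $|n|\le1/\delta$.

On $S_{A\delta}$ the difference $h_\delta'(z)-\bar h'(\re z)$ tends uniformly to $0$. So for small $\delta$ the map $h_\delta$ is injective there, and its image contains $S_{A\delta/C}$ and is contained in $S_{CA\delta}$, where $C$ depends only on $\bar h$. It follows that tracking is preserved by composition and inversion.

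Let $\bx_\delta$ track $\bar\bx$. Then each $p_j(\bx_\delta)$ tracks $\bar p_j$, so $\bx_\delta$ is $(\delta,\eta/2)$-close for small $\delta$. Each derivative of $f-w(\bx_\delta)$ is bounded on $S_\delta$, and on $\RR$ tends to $0$ faster than any power of $\delta$. By Taylor's formula along vertical segments, $\|f-w(\bx_\delta)\|_{\nu,\delta}$ also tends to $0$ faster than any power of $\delta$.
\end{proof}

\begin{lemma}\label{lem:step}
There is a constant $C_1$ with the following property. Let $\bx$ be $(\delta,\eta)$-close, let $\|f-w(\bx)\|_{\nu,\delta}\le\e$, and let $C_1\e\le\rho<\delta$. Then there is $\bx^+\in(G^\omega)^{2g}$ such that each $p_j^+=p_j(\bx^+)$ extends holomorphically to $S_{\delta-\rho}$, and
\[
\|p_j^+-p_j\|_{\nu+1,\delta-\rho}\le C_1\rho^{-\nu-1}\e,\qquad
\|f-w(\bx^+)\|_{\nu,\delta-\rho}\le C_1\rho^{-\nu}\e^2 .
\]
\end{lemma}

\begin{proof}
Taking $C_1$ large, we may assume that $\e$ is small. Put $e=(f-w(\bx))/w(\bx)'$. Proposition \ref{prop:linear} gives a correction $\xi$ with $L_\bx\xi=e$ and $|\xi|=O(\e)$. Let $\bx^+=\bx+\xi$, which lies in $(G^\omega)^{2g}$. Define $t_j\in G^\omega$ by
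\[
x_{i(j)}^+u_j=v_jt_j,\qquad\text{that is,}\qquad v_j(t_j(z))=v_j(z)+\xi_{i(j)}(u_j(z)).
\]
For either sign of $\sigma_j$ this says that $y_j^+p_{j-1}=p_jt_j^{\sigma_j}$. So by induction
\begin{equation}\label{eq:pplus}
p_j^+=p_j\,t_j^{\sigma_j}\cdots t_1^{\sigma_1}.
\end{equation}

On $S_\delta$ the functions $1/v_j'$ and $v_j''$ are $O(1)$, while $\xi_{i(j)}\circ u_j$ and its derivative are $O(\e)$. Apply Rouch\'e's theorem, in a disc of radius $O(\e)$ about $z$, to the equations defining $t_j(z)$ and $t_j^{-1}(z)$. It shows that both maps extend holomorphically to a strip $S_{\delta-O(\e)}$, where
\[
t_j^{\pm1}(z)=z\pm Z_j(z)+O(\e^2),\qquad Z_j=\frac{\xi_{i(j)}\circ u_j}{v_j'} .
\]
Both $Z_j$ and $Z_j'$ are $O(\e)$. Hence, if $C_1$ is large, \eqref{eq:pplus} extends $p_j^+$ to $S_{\delta-\rho/2}$. On this strip $p_j^+-p_j=O(\e)$ and
\[
w(\bx^+)=w(\bx)+w(\bx)'\sum_j\sigma_jZ_j+O(\e^2)=w(\bx)+w(\bx)'\,L_\bx\xi+O(\e^2)=f+O(\e^2).
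\]
Cauchy's estimates give the two inequalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Take $\delta$ small, and put $\delta_n=(1+2^{-n})\delta/2$ and $\rho_n=\delta_n-\delta_{n+1}=2^{-n-2}\delta$. Let $\bx_0$ be given by Lemma \ref{lem:start}. We construct $(\delta_n,\eta)$-close tuples $\bx_n$ with
\[
\|f-w(\bx_n)\|_{\nu,\delta_n}\le\rho_n^{\nu+3}.
\]
Given $\bx_n$, apply Lemma \ref{lem:step} with $\rho=\rho_n$ and $\e=\rho_n^{\nu+3}$. For small $\delta$ we have, for all $n$,
\[
C_1\rho_n^{\nu+3}\le\rho_n,\qquad C_1\rho_n^{\nu+6}\le\rho_{n+1}^{\nu+3},\qquad \sum_{k\ge0}C_1\rho_k^2\le\eta/2 .
\]
The first inequality shows that the lemma applies. The second gives the required bound on the new error. The third bounds the total change in each $p_j$, and so shows that $\bx_{n+1}$ is $(\delta_{n+1},\eta)$-close.

The maps $p_j(\bx_n)$ converge uniformly on $S_{\delta/2}$. Their derivatives on $\RR$ are bounded below by a positive constant, so their limits lie in $G^\omega$. Since $x_{i(j)}=v_ju_j^{-1}$, the tuples $\bx_n$ converge to some $\bx\in(G^\omega)^{2g}$, and $w(\bx)=f$. Each $p_j(\bx)$ is within $\eta$ of $\bar p_j$ in $C^{\nu+1}(\RR)$. As $\nu$ may be taken arbitrarily large, and then $\eta$ arbitrarily small, such solutions approximate $\bar\bx$ in the $C^\infty$ topology.
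\end{proof}

Together with Section \ref{sec:finite} and Proposition \ref{prop:smooth}, this also completes the proof of Theorem \ref{thm:main}.

\begin{thebibliography}{99}

\bibitem{BIP}
D.~Burago, S.~Ivanov and L.~Polterovich.
Conjugation-invariant norms on groups of geometric origin.
In \emph{Groups of diffeomorphisms}, Adv. Stud. Pure Math. 52, pages 221--250. Math. Soc. Japan, 2008.

\bibitem{EHN}
D.~Eisenbud, U.~Hirsch and W.~Neumann.
Transverse foliations of Seifert bundles and self homeomorphism of the circle.
\emph{Comment. Math. Helv.}, 56:638--660, 1981.

\bibitem{Epstein}
D.~B.~A. Epstein.
Commutators of $C^\infty$-diffeomorphisms.
\emph{Comment. Math. Helv.}, 59:111--122, 1984.

\bibitem{Ghys}
\'E.~Ghys.
Rigidit\'e diff\'erentiable des groupes fuchsiens.
\emph{Publ. Math. IH\'ES}, 78:163--185, 1993.

\bibitem{Herman}
M.~R. Herman.
Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations.
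\emph{Publ. Math. IH\'ES}, 49:5--233, 1979.

\bibitem{Mather}
J.~N. Mather.
Commutators of diffeomorphisms.
\emph{Comment. Math. Helv.}, 49:512--528, 1974.

\bibitem{Milnor}
J.~Milnor.
On the existence of a connection with curvature zero.
\emph{Comment. Math. Helv.}, 32:215--223, 1958.

\bibitem{Moser}
J.~Moser.
A rapidly convergent iteration method and non-linear differential equations II.
\emph{Ann. Scuola Norm. Sup. Pisa}, 20:499--535, 1966.

\bibitem{NY}
S.~Nariman and M.~Yazdi.
Problem list on foliations and diffeomorphism groups.
arXiv:2503.18274, 2025.

\bibitem{Thurston}
W.~Thurston.
Foliations and groups of diffeomorphisms.
\emph{Bull. Amer. Math. Soc.}, 80:304--307, 1974.

\bibitem{Tsuboi}
T.~Tsuboi.
On the uniform perfectness of diffeomorphism groups.
In \emph{Groups of diffeomorphisms}, Adv. Stud. Pure Math. 52, pages 505--524. Math. Soc. Japan, 2008.

\bibitem{Wicks}
M.~J. Wicks.
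Commutators in free products.
\emph{J. London Math. Soc.}, 37:433--444, 1962.

\bibitem{Wood}
J.~W. Wood.
Bundles with totally disconnected structure group.
\emph{Comment. Math. Helv.}, 46:257--273, 1971.

\bibitem{Yoccoz}
J.-C. Yoccoz.
Centralisateurs et conjugaison diff\'erentiable des diff\'eomorphismes du cercle.
\emph{Ast\'erisque}, 231:89--242, 1995.

\end{thebibliography}
\end{document}
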